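# Nearest Neighbor Selection for Optimal Sparsification of Minkowski Sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how many summands of a Minkowski sum in $\mathbb R^n$ must be kept to reproduce the sum within a factor $1\pm\varepsilon$. We treat the weights of the summands as the state of a control system with finitely many actions. We give this system a storage function built from the volumes of two Wulff shapes, and we choose each action by a nearest neighbor rule. The closed loop yields a reweighting with at most $\lceil 12n/\varepsilon^2\rceil$ nonzero weights. In particular, every zonoid is approximated by this many segments, and every $n$-dimensional subspace of $L_1$ embeds almost isometrically in $\ell_1$ of this dimension. This settles Schechtman's sparsification problem, for which the best earlier bound was $O(n\varepsilon^{-2}\log(1/\varepsilon))$. We also prove that $cn/\varepsilon^2$ segments are necessary when $\varepsilon\ge n^{-1/2}$, even if their directions can be chosen freely.

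## 1. Introduction

Many objects in geometry and computation are sums of a large number of simple convex pieces. Examples are the reachable set of a discrete-time linear system with bounded inputs, the loss in $\ell_1$ regression, and the cut function of a hypergraph. It is often desirable to replace such a sum by a short one. In this paper we determine how short it can be.

We consider Minkowski sums
$$K=K_1+\dots+K_N\tag{1}$$
of compact convex sets in $\mathbb R^n$. When the sets are symmetric about the origin, the goal is to find weights $w_i\ge0$, few of them nonzero, such that
$$(1-\varepsilon)K\subseteq\sum_i w_iK_i\subseteq(1+\varepsilon)K.\tag{2}$$
Two questions arise: a) how should the summands be selected? and b) how many are needed?

The first question has been studied mostly for segments, where $K$ is a zonotope. Schechtman (1987) showed that $O(n^2\varepsilon^{-2}\log(1/\varepsilon))$ segments suffice. Bourgain, Lindenstrauss and Milman (1989) obtained a nearly linear dependence on $n$, and Talagrand (1990) proved the bound $O(n\varepsilon^{-2}\log n)$. Schechtman's sparsification problem, restated in Reis (2026, Conjecture 2), asks whether $O(n/\varepsilon^2)$ segments always suffice, as they do for the Euclidean ball (Gordon, 1985). The closest result is due to Reis and Rothvoss (2026), who obtained $O(n\varepsilon^{-2}\log(1/\varepsilon))$. For general symmetric summands, Jambulapati, Lee, Liu and Sidford (2023) proved the bound $O(n\varepsilon^{-2}\log(n/\varepsilon)\log^{5/2}n)$. Related work on sparsification and Helly-type theorems is found in Friedland (2026).

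On the second question, cut functions of graphs show that order $n/\varepsilon^2$ segments can be necessary when only the given segments may be reweighted (Andoni et al., 2016). For approximation by arbitrary zonotopes, the lower bounds known to us, such as that of Li, Wang and Woodruff (2021), lose at least logarithmic factors.

We show that $\lceil12n/\varepsilon^2\rceil$ summands suffice for every sum (1), with translations allowed if the summands are not symmetric. We also show that this order is optimal for approximation by arbitrary zonotopes.

Our selection rule resembles the nearest neighbor control of Almuzakki, Jayawardhana and Tanwani (2020). They use a finite set of actions whose convex hull surrounds the origin, such as the vertices of a regular simplex. Applying the action nearest to the negative output keeps a storage function from growing, and an observability estimate then bounds the state. Our rule can be written in a similar form in discrete time, with one action for each summand.

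Two ideas are borrowed. The first is to measure a containment by the volume of the admissible translations, and to use the convexity of this volume in the weight of one segment. We owe it to Reis and Rothvoss (2026). The second is to add one term at a time between a lower and an upper barrier, as in Batson, Spielman and Srivastava (2012). The new ingredient is a storage function in which the Brunn–Minkowski inequality couples the two barriers. This is what removes the logarithm.

Section 2 formulates the problem and recalls the facts we use. Section 3 presents the selection rule and proves the upper bound. Section 4 treats seminorms, zonoids and cut functions. Section 5 proves the lower bound, and Section 6 concludes.

## 2. Preliminaries and Problem Formulation

**Notation.** We write $\|\cdot\|$ for the Euclidean norm and the induced matrix norm, $e_i$ for the coordinate vectors, and $\mathbf 1$ for the vector of ones. The support function of a compact convex set $A$ is $h_A(x)=\max_{z\in A}\langle z,x\rangle$. We abbreviate $h_i=h_{K_i}$, so that $h_K=\sum_ih_i$. Logarithms are natural.

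### 2.1. Sparsification problem with few summands

We address the following problem.

**Sparse approximation of a Minkowski sum.** Given (1) and $\varepsilon\in(0,1)$, find $w\in\mathbb R^N_{\ge0}$ with few nonzero entries, and $z,z'\in\mathbb R^n$, such that
$$z+(1-\varepsilon)K\subseteq\sum_iw_iK_i\subseteq z'+(1+\varepsilon)K.\tag{3}$$

We work under the following assumption.

**(A0)** Each $K_i$ contains the origin and at least one other point, and $K$ has nonempty interior.

This loses no generality. We can translate the summands, discard those that are points, and pass to the linear span of $K$.

A *zonotope* is a finite sum of segments $[-v_i,v_i]$, and a *zonoid* is a Hausdorff limit of zonotopes. Let $m(n,\varepsilon)$ be the least $m$ such that, for every zonoid $Z\subset\mathbb R^n$, some zonotope $Z'$ with at most $m$ segments satisfies $(1-\varepsilon)Z\subseteq Z'\subseteq(1+\varepsilon)Z$.

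### 2.2. Wulff shapes: basic notions

For a continuous function $\varphi$ on the unit sphere, its *Wulff shape* is the compact convex set
$$[\varphi]=\{z\in\mathbb R^n:\langle z,x\rangle\le\varphi(x)\text{ for all unit vectors }x\}.$$
It may be empty. We use the following classical facts (Schneider, 2014, Sections 5.1, 7.1 and 7.5). Here $S_W$ is the surface area measure of a convex body $W$ with nonempty interior.

**(F1)** Let $A$ be compact and convex. The integral $\int h_A\,dS_W$ equals $n$ times the mixed volume $V(W,\dots,W,A)$. It is nondecreasing in $W$ under inclusion, and it is positive unless $A$ is a point. For $t\ge0$,
$$\operatorname{vol}(W+tA)\ge\operatorname{vol}W+t\int h_A\,dS_W .$$

**(F2)** (Aleksandrov's lemma.) If $[\varphi]$ has nonempty interior and $\psi$ is continuous, then
$$\frac{d}{dt}\Big|_{t=0}\operatorname{vol}[\varphi+t\psi]=\int\psi\,dS_{[\varphi]}.$$
The usual statement assumes $\varphi>0$, and a translation reduces to that case.

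**(F3)** (Brunn–Minkowski.) For nonempty compact convex sets $W$ and $W'$,
$$\operatorname{vol}(W+W')^{1/n}\ge(\operatorname{vol}W)^{1/n}+(\operatorname{vol}W')^{1/n}.$$

## 3. Nearest-Neighbor Selection for Minkowski Sums

Throughout this section (A0) holds. For $c\in\mathbb R^N$, with entries of either sign, put
$$W(c)=\Big[\sum_ic_ih_i\Big],\qquad F(c)=\frac{\operatorname{vol}W(c)}{\operatorname{vol}K}.$$
The function $F$ is nondecreasing in each variable, and $F(s\mathbf 1)=s^n$ for $s\ge0$. The set $\{F>0\}$ is open. On this set, (F2) shows that the directional derivatives of $F$ exist and are linear in the direction, with
$$\partial_iF(c)=\frac1{\operatorname{vol}K}\int h_i\,dS_{W(c)}>0.\tag{4}$$

The function $F$ is also continuous along every line with direction $e_i$ or $\mathbf 1$. Only the endpoint of the half-line on which $F>0$ needs checking. There $F=0$, and the Wulff shapes decrease to the Wulff shape at the endpoint, so their volumes tend to zero.

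The next lemma says that, in each variable separately, $F$ lies above its tangent lines.

**Lemma 1.** *If $F(c)>0$, then $F(c+te_i)\ge F(c)+t\,\partial_iF(c)$ for all $i$ and all $t\in\mathbb R$.*

*Proof.* For $t\ge0$ we have $W(c+te_i)\supseteq W(c)+tK_i$, and the claim follows from (F1).

Let $t<0$, and put $\omega(s)=F(c+se_i)$. If $s\le0$ and $\omega(s)>0$, then $W(c+se_i)\subseteq W(c)$. By (4) and the monotonicity in (F1), $\omega'(s)\le\omega'(0)$. The mean value theorem now gives the claim when $\omega(t)>0$. Otherwise, let $s_0\in[t,0)$ be the largest zero of $\omega$. Then
$$\omega(t)=0=\omega(s_0)\ge\omega(0)+s_0\omega'(0)\ge\omega(0)+t\omega'(0).\qquad\square$$

### 3.1. Storage function and output

Define
$$G(c)=\min_{s\in\mathbb R}\big\{s-\log F(c+s\mathbf 1)\big\}-n+n\log n,\tag{5}$$
with $-\log0=+\infty$. The minimum is attained, because $F(c+s\mathbf 1)$ is continuous in $s$, positive for large $s$, and at most $(s+\max_ic_i)_+^n$. The constant is chosen so that $G(0)=0$.

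For each $c$, fix a minimizer $s(c)$ and let
$$p_i(c)=\frac{\partial_iF}{F}\big(c+s(c)\mathbf 1\big).$$
By (4) and the first-order condition in (5),
$$p_i(c)>0,\qquad\sum_ip_i(c)=1.\tag{6}$$

We regard $c$ as the state. The *storage function* and the *output* are
$$H(c)=G(c)+G(-c),\qquad y(c)=p(-c)-p(c).$$
The following lemma plays the role of a dissipation inequality.

**Lemma 2.** *If $0\le t<1/p_i(-c)$, then*
$$G(c+te_i)\le G(c)-\log\big(1+tp_i(c)\big),$$
$$G(-c-te_i)\le G(-c)-\log\big(1-tp_i(-c)\big).$$

*Proof.* Use $s(c)$ and $s(-c)$, respectively, as trial values in (5), and apply Lemma 1. $\square$

### 3.2. An observability estimate

We next show that a bound on the storage traps the weighted sum between two nearby multiples of $K$.

**Lemma 3.** *For every $c\in\mathbb R^N$ there are $\mu\in\mathbb R$, $\sigma>0$ and $z,z'\in\mathbb R^n$ such that*
$$(\mu-n\sigma)h_K+\langle z,\cdot\rangle\le\sum_ic_ih_i\le(\mu+n\sigma)h_K+\langle z',\cdot\rangle\tag{7}$$
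*and*
$$2n(\sigma-1-\log\sigma)\le H(c),\qquad\mu\ge-G(c)-n\log2.\tag{8}$$

*Proof.* Put $a=-s(c)$ and $b=s(-c)$. The sets $W_-=W(c-a\mathbf 1)$ and $W_+=W(b\mathbf 1-c)$ have nonempty interior. Adding their defining inequalities gives $h_{W_-+W_+}\le(b-a)h_K$. Hence $b>a$ and
$$W_-+W_+\subseteq(b-a)K.\tag{9}$$
Let $\mu=(a+b)/2$ and $\sigma=(b-a)/(2n)$. Any $z\in W_-$ and $z'\in-W_+$ satisfy (7).

Write $\operatorname{vol}W_\pm=(nr_\pm)^n\operatorname{vol}K$. By (9) and (F3), $r_-+r_+\le2\sigma$. By (5),
$$G(c)=-a-n(1+\log r_-),\qquad G(-c)=b-n(1+\log r_+).$$
Adding these and using $r_-r_+\le\sigma^2$ gives the first inequality in (8). For the second, $r_-\le2\sigma$ gives
$$\mu=a+n\sigma\ge-G(c)+n(\sigma-1-\log\sigma)-n\log2,$$
and $\sigma-1-\log\sigma\ge0$. $\square$

### 3.3. The closed loop

Take the action set
$$\mathcal U=\{u_1,\dots,u_N\},\qquad u_i=e_i-\tfrac1N\mathbf 1.$$
These points are the vertices of a regular simplex in $\mathbf 1^\perp$ with barycenter at the origin. By (6), the output $y(c)$ also lies in $\mathbf 1^\perp$. Adding a multiple of $\mathbf 1$ to $c$ does not change $H$. We therefore carry out the action $u_i$ by a step along $e_i$, which changes only one weight.

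Fix $\beta\in(0,1)$. Starting from $c^0=0$, let
$$i_k\in\operatorname*{arg\,min}_i\|u_i+y(c^k)\|,\qquad c^{k+1}=c^k+\frac{\beta}{p_{i_k}(-c^k)}\,e_{i_k}.\tag{10}$$

**Proposition 1.** *Let $\varepsilon\in(0,1)$, $m=\lceil12n/\varepsilon^2\rceil$ and $\beta=\frac43\sqrt{n/m}$. Then a positive multiple $w$ of the state $c^m$ of (10) satisfies (3) for some $z,z'$. It has at most $m$ nonzero entries.*

*Proof.* The actions have equal length, so the nearest neighbor rule minimizes $\langle u_i,y\rangle=y_i$. Since $\sum_iy_i=0$, this minimum is nonpositive. Thus
$$p_{i_k}(c^k)\ge p_{i_k}(-c^k).$$
By Lemma 2, each step lowers $G(c)$ by at least $\log(1+\beta)$ and raises $G(-c)$ by at most $-\log(1-\beta)$. Therefore
$$G(c^m)\le-m\log(1+\beta),\qquad H(c^m)\le-m\log(1-\beta^2).\tag{11}$$

Let $\lambda=m/n\ge12$, so that $\beta^2=16/(9\lambda)$. The function $-\lambda\log(1-16/(9\lambda))$ is decreasing, and it is less than $2$ at $\lambda=12$. Hence $H(c^m)\le2n$. Apply Lemma 3 to $c^m$. We get $\sigma-\log\sigma\le2$, and so $\sigma<3.15$.

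Since $\beta<0.385$, we have $\log(1+\beta)\ge0.84\beta$. Also $\log2\le0.201\sqrt\lambda$. By (8) and (11),
$$\mu/n\ge\lambda\log(1+\beta)-\log2\ge0.919\sqrt\lambda .$$
Consequently
$$\frac{n\sigma}{\mu}\le\frac{3.15}{0.919\sqrt\lambda}\le\sqrt{\frac{12}{\lambda}}\le\varepsilon .$$
Divide (7) by $\mu$ and recall that $h_K\ge0$. This gives (3) with $w=c^m/\mu$. Each step changes one entry, so $w$ has at most $m$ nonzero entries. $\square$

**Remark 1.** The two estimates in (11) explain the rate. The size $\mu$ of the weighted sum grows by about $\beta$ per step. The nearest neighbor rule makes the first-order change of the storage nonpositive, so the storage grows by only about $\beta^2$ per step. After $n/\beta^2$ steps, the gap between the barriers is still of order $n$, while $\mu$ is of order $n/\beta$.

### 3.4. An illustrative example

**Example 1.** Let $N=n$ and $K_i=[-e_i,e_i]$. Then $F(c)=\prod_i(c_i)_+$. With $a$ and $b$ as in Lemma 3,
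$$p_i(c)=\frac1{c_i-a},\qquad p_i(-c)=\frac1{b-c_i}.$$
Condition (6) fixes the values of the two barrier functions of Batson, Spielman and Srivastava (2012) for the matrix $\operatorname{diag}(c)$. The rule (10) increases a smallest weight. For general summands, the Wulff volume replaces the determinant.

## 4. Nearest-Neighbor Selection for Symmetric Summands

When the summands are symmetric, the translations in (3) can be dropped.

**Proposition 2.** *Let $\nu_1,\dots,\nu_N$ be seminorms on $\mathbb R^n$, and let $\varepsilon\in(0,1)$. There is $w\in\mathbb R^N_{\ge0}$ with at most $\lceil12n/\varepsilon^2\rceil$ nonzero entries such that*
$$(1-\varepsilon)\sum_i\nu_i(x)\le\sum_iw_i\nu_i(x)\le(1+\varepsilon)\sum_i\nu_i(x)\quad\text{for all }x\in\mathbb R^n.$$
*Equivalently, (2) can be achieved with this many summands whenever the $K_i$ are symmetric about the origin.*

*Proof.* Each $\nu_i$ is the support function of a symmetric compact convex set $K_i$. Reduce to (A0) and apply Proposition 1. Write (3) in terms of support functions, and average the inequalities at $x$ and $-x$. The linear terms cancel. $\square$

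The first application answers Schechtman's problem.

**Corollary 1.** *For all $n$ and all $\varepsilon\in(0,1)$,*
$$m(n,\varepsilon)\le\lceil12n/\varepsilon^2\rceil .$$
*For every $n$-dimensional subspace $X$ of $L_1$, there is a linear map $T:X\to\ell_1^{\lceil12n/\varepsilon^2\rceil}$ such that $(1-\varepsilon)\|f\|_1\le\|Tf\|_1\le(1+\varepsilon)\|f\|_1$ for all $f\in X$.*

*Proof.* For a zonotope, apply Proposition 2 to $\nu_i(x)=|\langle v_i,x\rangle|$. For a zonoid, apply this to a sequence of zonotopes converging to it. The approximants have a fixed number of uniformly bounded generators, so a subsequence converges to the required zonotope.

If $f_1,\dots,f_n$ is a basis of $X$, then $x\mapsto\|\sum_jx_jf_j\|_1$ is the support function of a zonoid. The generators of its approximant are the coordinates of $T$. $\square$

**Corollary 2.** *Let $f_1,\dots,f_N$ be symmetric submodular functions on an $n$-element set, with $f_i(\emptyset)=0$. Some nonnegative combination of at most $\lceil12n/\varepsilon^2\rceil$ of them agrees with $\sum_if_i$ within a factor $1\pm\varepsilon$ on every subset. In particular, every weighted hypergraph on $n$ vertices has a cut sparsifier with this many hyperedges.*

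*Proof.* The Lovász extension of each $f_i$ is convex, positively homogeneous and even. It is therefore a seminorm. Apply Proposition 2 and evaluate at indicator vectors. This reduction is the one used by Jambulapati et al. (2023). $\square$

## 5. Minimal Number of Segments: Constructions and Bounds

We now show that Corollary 1 has the right order. We construct $e^{cnM}$ well separated zonotopes with $M$ segments each. A volume count then shows that zonotopes with far fewer segments cannot approximate them all.

In this section, $c$ and $C$ denote positive absolute constants that may change from line to line. We assume that $n$ is large, and we set
$$n\le M\le n^2/48,\qquad\eta=\sqrt{n/M}.$$
Let $\gamma$ be a standard normal variable and $g$ a standard Gaussian vector in $\mathbb R^n$. Put $f(t)=\mathbb E|t+\gamma|$. For an $M$-tuple $A=(a_j)$ of unit vectors, define
$$Z_A=\frac1M\sum_j[-a_j,a_j],\qquad\Phi_A(x)=\mathbb E\,h_{Z_A}(x+g)=\frac1M\sum_jf(\langle a_j,x\rangle).$$
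A *random tuple* has independent entries that are uniform on the sphere. Let $\bar\Phi$ be the expectation of $\Phi_A$ over random tuples.

We use the following standard estimate. It combines the entropy bound for VC classes (van der Vaart and Wellner, 1996, Theorems 2.6.7 and 2.14.1) with the concentration inequality of Talagrand (1996).

**(F4)** Let $a_1,\dots,a_M$ be i.i.d., let $0\le\xi\le\theta$, and put $V=M\,\mathbb E\xi(a_1)^2$. Let $\mathcal S$ be a suitably measurable class of sets with VC dimension $O(n)$. With probability at least $1-e^{-5n}$,
$$\sup_{S\in\mathcal S}\Big|\sum_j\big((\xi1_S)(a_j)-\mathbb E(\xi1_S)(a_j)\big)\Big|\le C\big(\sqrt{nV}+n\theta\big).$$

**Lemma 4.** *With probability at least $1/2$, a random tuple satisfies*
$$\sup_{x\in\mathbb R^n}\|\nabla^2(\Phi_A-\bar\Phi)(x)\|\le\frac{C\eta}n,\qquad\sup_{\|v\|=1}\sum_j\langle a_j,v\rangle^4\le C.\tag{12}$$

*Proof.* Fix a unit vector $v$, and let $\xi_j=\langle a_j,v\rangle^2$. The moments of $n\xi_j$ are at most those of $\gamma^2$. Hence $\mathbb E\xi_j^2\le3/n^2$ and $\mathbb Ee^{n\xi_j/4}\le\sqrt2$. Put
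$$\theta=\frac1{n\eta},\qquad\xi_j'=\min(\xi_j,\theta),\qquad\xi_j''=\xi_j-\xi_j'.$$
Each of the following three bounds holds with probability at least $1-e^{-5n}$.

(i) $\sum_j\xi_j''\le C$. Indeed, since $M=n/\eta^2$,
$$\mathbb E\exp\Big(\frac n4\sum_j\xi_j''\Big)\le\big(1+\sqrt2e^{-1/(4\eta)}\big)^M\le e^{Cn}.$$
This also gives $\mathbb E\sum_j\xi_j''\le C$.

(ii) $\sum_j(\xi_j')^2\le Cn\theta^2\le C$. This is Chernoff's bound, since the variables $(\xi_j'/\theta)^2$ lie in $[0,1]$ and have total mean at most $3n$.

(iii) For all slabs $S=\{a:|\langle a,x\rangle|\le t\}$, the sum $\sum_j\xi_j'1_S(a_j)$ is within $C/\eta$ of its mean. This is (F4).

The function $f''$ is twice the normal density. It is therefore a mixture of indicators of symmetric intervals, with total weight less than one. By (i) and (iii), for all $x$,
$$|v^\top\nabla^2(\Phi_A-\bar\Phi)(x)\,v|\le\frac C{M\eta}=\frac{C\eta}n.$$
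By (i) and (ii), $\sum_j\xi_j^2\le C$.

Take a union bound over a $1/4$-net of the sphere with at most $9^n$ points. A bound for a quadratic form or a seminorm on this net extends to the sphere with a constant loss. This proves (12). $\square$

Call $A$ *regular* if it satisfies (12). Taking $x=0$ in the first bound gives $\|M^{-1}\sum_ja_ja_j^\top\|\le C/n$. Hence every regular tuple satisfies
$$\Phi_A(x)\le1+C\|x\|/\sqrt n.\tag{13}$$

**Lemma 5.** *There are absolute constants $R,\tau>0$, a set $\mathcal X$ of at most $e^{Cn}$ points of norm at most $R\sqrt n$, and a family $\mathcal A$ of at least $e^{cnM}$ regular tuples, such that*
$$\max_{x\in\mathcal X}|\Phi_A(x)-\Phi_{A'}(x)|\ge\tau\eta\quad\text{for all distinct }A,A'\in\mathcal A.\tag{14}$$

*Proof.* Put $Q(A,A')=\sum_{j,k}\langle a_j,a_k'\rangle^4$. Fix a regular $A$, and let $q(v)=\sum_j\langle a_j,v\rangle^4$. By (12), $q^{1/4}$ is a $C$-Lipschitz function. Its mean on the sphere is at most $(3M/n^2)^{1/4}\le1/2$. By concentration on the sphere, a uniform $v$ satisfies $q(v)\ge1/4$ with probability at most $e^{-cn}$.

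Since $q\le C$ on the sphere, the inequality $Q(A,A')\ge M/2$ forces $q(a_k')\ge1/4$ for at least $cM$ indices $k$. For a random tuple $A'$, this has probability at most $2^Me^{-cnM}$.

Choose a maximal family $\mathcal A$ of regular tuples with $Q<M/2$ between distinct members. Every regular tuple has $Q\ge M/2$ with some member of $\mathcal A$. By Lemma 4, $|\mathcal A|\ge e^{cnM}$.

Let $A\ne A'$ belong to $\mathcal A$, and put $D=\Phi_A-\Phi_{A'}$. Since $\nabla D(0)=0$, (12) gives
$$\|\nabla^2D(x)\|\le C\eta/n,\qquad\|\nabla D(x)\|\le C\eta\|x\|/n.\tag{15}$$
The fourth normalized Hermite coefficient $\hat f_4$ of $f$ is nonzero, because $\mathbb Ef^{(4)}(\gamma)$ is twice the second derivative at zero of the $N(0,2)$ density. Apply the Gaussian Poincaré inequality, and project $D$ onto the Hermite polynomials of degree four:
$$\mathbb E\|\nabla D(g)\|^2\ge\operatorname{Var}D(g)\ge\frac{\hat f_4^{\,2}}{M^2}\big(Q(A,A)+Q(A',A')-2Q(A,A')\big)\ge\frac{\hat f_4^{\,2}\eta^2}{n}.$$
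Here we used $Q(A,A)\ge M$ and $Q(A',A')\ge M$.

By (15), if $R$ is a large enough constant, the event $\|g\|>(R-1)\sqrt n$ contributes at most half of this lower bound. So there is a point $x_0$ with
$$\|x_0\|\le(R-1)\sqrt n,\qquad\|\nabla D(x_0)\|\ge c\eta/\sqrt n.$$
Move from $x_0$ by a distance $s\sqrt n$ in the direction of this gradient. By (15), $D$ increases by at least $(cs-Cs^2)\eta$. Taking $s$ to be a small constant shows that $|D|\ge c\eta$ somewhere in the ball of radius $R\sqrt n$.

On this ball, $D$ is $C\eta/\sqrt n$-Lipschitz. We may therefore take for $\mathcal X$ a net of the ball whose mesh is a small constant times $\sqrt n$. $\square$

**Proposition 3.** *There is an absolute constant $c>0$ such that, for all $n$ and all $n^{-1/2}\le\varepsilon<1$,*
$$c\,n/\varepsilon^2\le m(n,\varepsilon)\le\lceil12n/\varepsilon^2\rceil .$$

*Proof.* The upper bound is Corollary 1. For the lower bound, we show that there are absolute constants $\kappa,\varepsilon_0\in(0,1/7)$ such that
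$$m(n,\varepsilon_0\eta)>\kappa M\tag{16}$$
for all large $n$ and all $M$ in the range of this section. The choice $M=\lfloor\varepsilon_0^2n/\varepsilon^2\rfloor$ then proves the proposition for large $n$ and $\varepsilon\le\varepsilon_0$. The remaining cases follow from $m(n,\varepsilon)\ge n$.

Suppose that (16) fails. For each $A\in\mathcal A$, choose an approximant of $Z_A$ with at most $\kappa M$ segments. Write it as $\sum_jw_j[-b_j,b_j]$, with unit vectors $b_j$. Averaging support functions over the sphere gives $\sum_jw_j\le2$. By splitting segments and adding zero weights, we may assume that there are exactly $k=2\lceil\kappa M\rceil$ terms, each with $w_j\le4/k$.

Gaussian smoothing preserves the inequalities between the support functions. By (13), on $\mathcal X$ the function $\sum_jw_jf(\langle b_j,x\rangle)$ is within $C\varepsilon_0\eta$ of $\Phi_A(x)$. Round the weights down to multiples of $k^{-3}$. This changes the function by at most $C\sqrt n/k^2$. For small $\varepsilon_0$ and large $n$, we obtain
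$$\Big|\sum_jw_jf(\langle b_j,x\rangle)-\Phi_A(x)\Big|\le\frac{\tau\eta}4\quad\text{for all }x\in\mathcal X.\tag{17}$$
There are at most $(4k^2+1)^k\le e^{nk}$ rounded weight vectors. Fix one of them, $w$, and let $\mathcal A_w$ be the set of tuples that produce it. We now bound $|\mathcal A_w|$.

Let $\delta=c_0\sqrt\kappa$, where $c_0$ is a small absolute constant. For $x\in\mathcal X$ and $Y=(y_1,\dots,y_k)\in\mathbb R^{nk}$, put
$$f_x(t)=\mathbb E\Big|t+\sqrt{1-\delta^2\|x\|^2/n}\;\gamma\Big|,\qquad\Psi_x(Y)=\sum_jw_jf_x(\langle y_j,x\rangle).$$
For $A\in\mathcal A_w$, let
$$\Omega_A=\big\{Y:\|Y\|\le2\sqrt k\ \text{ and }\ |\Psi_x(Y)-\Phi_A(x)|<\tau\eta/2\text{ for all }x\in\mathcal X\big\}.$$
By (14), these sets are pairwise disjoint.

Take the vectors $b_j$ belonging to $A$, and set $y_j=b_j+\delta g_j/\sqrt n$, where the $g_j$ are independent standard Gaussian vectors. By the choice of $f_x$,
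$$\mathbb E\Psi_x(Y)=\sum_jw_jf(\langle b_j,x\rangle).$$
As a function of $(g_j)$, the variable $\Psi_x(Y)$ has Lipschitz constant at most $\delta R\|w\|\le\delta R\sqrt{8/k}$. Gaussian concentration gives
$$\mathbb P\big(|\Psi_x(Y)-\mathbb E\Psi_x(Y)|\ge\tau\eta/4\big)\le2e^{-c\eta^2k/\delta^2}\le2e^{-cn/c_0^2}.$$
Choose $c_0$, independently of $\kappa$, so small that the sum of these probabilities over $\mathcal X$ is at most $1/4$. Since $\delta\le1/2$, Markov's inequality shows that $\|Y\|\le2\sqrt k$ with probability at least $3/4$. Together with (17), this gives $\mathbb P(Y\in\Omega_A)\ge1/2$.

The density of $Y$ is at most $(n/(2\pi\delta^2))^{nk/2}$. Hence
$$\operatorname{vol}\Omega_A\ge\tfrac12(2\pi\delta^2/n)^{nk/2}.$$
The ball of radius $2\sqrt k$ in $\mathbb R^{nk}$ has volume at most $(8\pi e/n)^{nk/2}$. By disjointness, $|\mathcal A_w|\le2(4e/\delta^2)^{nk/2}$. Summing over $w$ yields
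$$e^{cnM}\le|\mathcal A|\le\exp\big(C\kappa\log(2/\kappa)\,nM\big).$$
This is false for a sufficiently small constant $\kappa$, which proves (16). $\square$

**Remark 2.** Some restriction on $\varepsilon$ is necessary in the lower bound. In a fixed dimension, $m(n,\varepsilon)$ grows more slowly than $\varepsilon^{-2}$ as $\varepsilon\to0$; see Matoušek (1996).

## 6. Conclusions and Further Research

A nearest neighbor rule reduces every Minkowski sum in $\mathbb R^n$ to $\lceil12n/\varepsilon^2\rceil$ summands. For zonoids, and hence for embeddings of subspaces of $L_1$ into $\ell_1^m$, this order is exact when $\varepsilon\ge n^{-1/2}$.

Two questions remain open here. The rule uses mixed volumes of Wulff shapes, and we do not claim that it runs in polynomial time. Lemma 1 is specific to Minkowski addition, so sums of $p$-th powers of seminorms with $p\ne1$ would need a different storage function.
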